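\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\cO{\mathcal O}
\newcommand\sO{\mathscr O}
\newcommand\hO{\widehat{\mathscr O}}
\newcommand\fX{\mathfrak X}
\newcommand\cT{\mathcal T}
\newcommand\cI{\mathcal I}
\renewcommand\phi\varphi
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ha}{Ha}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemm}[theor]{Lemma}
\newtheorem{corr}[theor]{Corollary}
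\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theor]{Remark}
\newtheorem{exemple}[theor]{Example}
\numberwithin{equation}{section}

\title[Hodge--Tate periods of families]{The Hodge--Tate periods of families of
$p$-divisible $\cO$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a $p$-divisible group over a projective $p$-adic base, with an action of
the ring of integers $\cO$ of a finite extension of $\QQ_p$. Its Hodge bundles have
two integral structures, one from de Rham cohomology and one from the Hodge--Tate
map. We compute the secondary Chern character which compares them, in every degree
and with no condition on $p$, on the ramification of $\cO$, or on Hasse invariants.
In degree $l$ it is given by an Artin conductor and by the logarithmic derivative
of an Euler factor at $s=l$. For CM groups over a point this is Colmez's local
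period formula. For an abelian scheme and $l\geq 2$, the sum over all primes
converges and gives the logarithmic derivatives of Artin $L$-functions which occur
in the conjecture of Maillot and R\"ossler.

\medskip
\noindent\textsc{R\'esum\'e.} Pour une famille de $\cO$-modules $p$-divisibles, on
exprime le caract\`ere de Chern secondaire de la suite de Hodge--Tate \`a l'aide de
facteurs d'Euler et de conducteurs d'Artin. Cela \'etend \`a toute dimension la
formule locale de Colmez.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and statement}

In 1993, Colmez \cite{Col} proposed a product formula for the periods of abelian
varieties with complex multiplication. His starting point is a local theorem: the
valuation of a $p$-adic period of a CM $p$-divisible group is given by an Artin
conductor and by the logarithmic derivative of an Euler factor at $s=1$. The sum of
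these valuations over all primes diverges. Once regularised, it leads to his
conjecture on Faltings heights, whose averaged form is proved in \cite{AGHM} and
\cite{YZ}.

Maillot and R\"ossler \cite{MR} extended the global conjecture to families. For an
abelian scheme with an action of a number ring, they predict that the arithmetic
Chern characters of degree $l$ of the eigenbundles of $H^1_{\mathrm{dR}}$ are
governed by the numbers $L'(\chi,1-l)/L(\chi,1-l)$. Their evidence comes from the
arithmetic Riemann--Roch and Lefschetz theorems, where these numbers appear at the
archimedean place. One may ask whether, as in Colmez's case, the Euler factor at
each prime $p$ is accounted for by $p$-adic periods.

The difficulty is that the valuations of these periods vary in a family. They are
well understood near the ordinary locus, through the theory of the canonical
subgroup \cite{Katz,Far}. Near the $\mu$-ordinary locus, the main step in
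Hernandez's construction of the canonical filtration \cite[\S 6.2]{Her} is the
formula
\begin{equation}\label{eqHer}
\deg\Coker(\alpha_{G,\tau}\otimes 1)=K_\tau+\frac{\Ha_\tau(G)}{p^f-1}.
\end{equation}
Here $G$ has an action of an unramified ring $\cO$ of degree $f$, the map
$\alpha_{G,\tau}$ is a component of its Hodge--Tate map, and $K_\tau$ depends only
on the signature. The prime $p$ must be large and the partial Hasse invariant
$\Ha_\tau(G)$ must be small. A complete family need not stay in this region. We
show that its periods nevertheless satisfy an exact formula in every degree, from
which the Hasse invariants have disappeared.

Let $F/\QQ_p$ be any finite extension, with ring of integers $\cO$, uniformiser
$\pi$ and ramification index $e$. For $\tau\in\cI=\Hom(F,\overline\QQ_p)$, let
$\bar\tau$ be the induced embedding of the residue field. Let $\sigma$ be the
Frobenius of $\overline\FF_p$, and normalise the valuation by $v(p)=1$. For a
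family $x=(x_\tau)_{\tau\in\cI}$ in a $\QQ$-vector space and an integer $l\geq1$,
put, following Colmez,
\[
Z_\tau(x,l)=\frac1e\sum_{n\geq1}p^{-nl}\sum_{\bar\tau'=\sigma^n\bar\tau}x_{\tau'},
\qquad
\Art_\tau(x)=\sum_{\substack{\tau'\neq\tau\\ \bar\tau'=\bar\tau}}
v(\tau\pi-\tau'\pi)\,(x_\tau-x_{\tau'}).
\]
The coefficient of each $x_{\tau'}$ in $Z_\tau(x,l)$ is a geometric series, which
we replace by its sum in $\QQ$.

Let $K/\QQ_p$ be a finite extension containing the conjugates of $F$. Let $\fX$ be
an integral, flat, projective $\cO_K$-scheme, with generic fibre $X$ of dimension
$d$ and special fibre $\fX_s$. Let $G$ be a $p$-divisible $\cO$-module over $\fX$,
that is, a $p$-divisible group with an action of $\cO$. The Hodge bundles
$\omega_{G,\tau}$ and $\Lie(G^D)_\tau$ on $X$ receive one integral structure from
de Rham cohomology and another from the Tate module. Their difference is measured
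by a secondary Chern character, which we call the \emph{period class} (Definition
\ref{defper}). Its component of degree $l$ lies in a Chow group of the special
fibre,
\[
\Per_l(G,\tau)\in A_{d+1-l}(\fX_s)_\QQ .
\]
It is a non-archimedean Bott--Chern class, of the kind introduced in \cite{BGS}.
Write $\spe$ for the specialisation of cycles from $X$ to $\fX_s$, normalised by
the divisor of $p$. Our main theorem is the following.

\begin{theor}\label{thmA}
Let $l\geq1$ and put $x_\tau=\spe\big(\ch_{l-1}(\omega_{G,\tau})\cap[X]\big)$. For
every $\tau\in\cI$,
\[
\Per_l(G,\tau)=Z_\tau(x,l)-\Art_\tau(x)-\frac{x_\tau}{p-1}.
\]
\end{theor}

The prime $p=2$ is allowed, $F$ may be wildly ramified, $\fX$ may be singular, and
the family may meet any Newton strata. The last term is the contribution of the
$p$-adic analogue of $2\pi i$. Note that the right-hand side depends only on the
Hodge bundles over the generic fibre.

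\subsection{Computation of the period class}

The integral structure defined by the Hodge--Tate map becomes locally free after a
finite cover and a blow-up. It is used in this way in \cite{AIP} and \cite{PS},
and the corresponding norms are used in \cite{PST} to define heights. We therefore
work on the limit of all alterations of $\fX$. There the map $x\mapsto x^p$ is an
isomorphism from $\sO/p^{1/p}$ to $\sO/p$. So a module killed by $p^{1/p}$ has a
Frobenius twist, although the base has characteristic $0$, and we show that the
twist multiplies its Chern character of degree $l$ by $p^l$. This is a secondary
version of the familiar argument for the vanishing of the Chern classes of de Rham
bundles in characteristic $p$ (compare \cite{WZ}).

We then embed the Dieudonn\'e module $M$ of $G$ in $T\otimes A_{\inf}$, where $T$
is the dual of the Tate module, and factor this embedding through the chain
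\[
M\subset\phi^{-1}M\subset\phi^{-2}M\subset\dots\subset T\otimes A_{\inf}.
\]
After specialisation by Fontaine's map $\theta$, the $n$-th step is built from
modules whose $n$-th Frobenius twists are Hodge bundles modulo $\pi$. It
contributes the $n$-th term of $Z_\tau(x,l)$. The conductor comes from the step
$\phi M\subset M$. For CM objects over a point, such a factorisation is the
classical product expansion of a Lubin--Tate period; see \cite{Col}, and \cite{HS}
in equal characteristic. In \cite{Her} the period map is divided by fixed
Lubin--Tate periods, which leaves a term depending on the Hasse invariant. Here
the factors vary with the family, and the remainder can be computed exactly.

\subsection{Application to abelian schemes}

Let $\mathcal A$ be an abelian scheme over a projective arithmetic variety, with an
action of the integers of a Galois number field $E$ with group $\Gamma$. After
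intersecting with line bundles, the classes $\ch_{l-1}(\omega_{\mathcal A,\gamma})$
give numbers $x_\gamma$, for $\gamma\in\Gamma$. The period classes above $p$, with
the contribution of $2\pi i$ removed, give numbers $\per_p(\gamma)$. The precise
definitions are in Section \ref{sect6}.

\begin{theor}\label{thmB}
Let $l\geq2$, and let $\chi$ be an irreducible character of $\Gamma$ such that
complex conjugation acts on the corresponding representation by $(-1)^l$. Then
\[
\sum_p\log p\sum_{\gamma\in\Gamma}\chi(\gamma)\per_p(\gamma)
=\left(\frac1{\chi(1)}\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\psi(l)-\log2\pi\right)
\sum_{\gamma\in\Gamma}\chi(\gamma)x_\gamma ,
\]
where $\psi$ is the digamma function. The sum over $p$ converges absolutely.
\end{theor}

The character $\chi$ need not be abelian, the formula is exact at the ramified
primes, and no regularisation is needed.

We do not prove the conjecture of Maillot and R\"ossler. Theorem \ref{thmB} shows
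that the $L$-values in it are the sum of the local terms by which the Hodge--Tate
integral structures differ from the de Rham ones. What remains is a global
identity for the Hodge--Tate structures, which is the analogue of Colmez's product
formula. We also treat only families with good reduction.

\subsection{Description of the article}

Section \ref{sect2} defines the Chern character of a torsion module and determines
its behaviour under Frobenius. Section \ref{sect3} defines the period class and
expresses the Hodge--Tate map in terms of Dieudonn\'e modules. Section \ref{sect4}
contains the main computation, which is valid in any weight. Theorem \ref{thmA} is
proved in Section \ref{sect5}, where we also deduce a formula for isogenies and
compare with known cases. Section \ref{sect6} proves Theorem \ref{thmB}.

\section{Notation and setting}\label{sect2}

We keep the notation of the introduction. Let $f$ be the residue degree of $F$ and
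let $C$ be the completion of $\overline\QQ_p$. For $r\in\QQ$, we write $p^r$ for
an element of $\overline\QQ_p$ of valuation $r$. Chow groups have rational
coefficients. The map $\spe:A_i(X)\to A_i(\fX_s)$ sends a subvariety to the
divisor of $p$ on its closure. It commutes with proper push-forward and with Chern
classes of vector bundles defined over the integral model \cite[\S20.3]{Ful}.

\subsection{Models and torsion modules}

Fix an algebraic closure $\Omega$ of the function field of $\fX$, containing
$\overline\QQ_p$. A \emph{model} is an integral scheme $Y$ with a projective
surjective morphism $h:Y\to\fX$, whose function field is a finite extension of
that of $\fX$ inside $\Omega$. The models form a cofiltered system. Its limit is a
quasi-compact locally ringed space $(\mathcal Z,\sO)$, the Riemann--Zariski space,
whose local rings are valuation rings of $\Omega$.

We shall often use the following remark. Let $\mathcal E$ be a vector bundle on a
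model. Any flag in its fibre at the generic point extends to a flag of subbundles
on a larger model, namely on the closure of the corresponding point in the flag
bundle.

Let $\cT$ be the category of finitely presented $\sO$-modules killed by a power of
$p$. A matrix over a valuation ring has a Smith normal form, and this form spreads
to a neighbourhood in $\mathcal Z$. Hence $\cT$ is abelian, and its objects are
locally of the form $\bigoplus\sO/a_i$ with $a_i\neq0$.

Call a coherent sheaf on a model \emph{good} if it is killed by a power of $p$ and
has local projective dimension at most $1$. By the usual limit argument, every
$Q\in\cT$ is the pull-back of a good sheaf $Q_Y$ on some model $Y$. Since $Y$ is
projective, there is a resolution
$0\to\mathcal E_1\to\mathcal E_0\to Q_Y\to0$ by vector bundles. It remains a
resolution on every larger model, because models are integral.

We use the localised Chern character $\ch^Y_{Y_s}$ of \cite[\S18.1,
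\S20.1]{Ful}. It is independent of the resolution, additive in exact sequences,
and satisfies the projection formula. If $D$ is an effective Cartier divisor
supported in $Y_s$ and $\mathcal E$ is a vector bundle on $Y$, then
\begin{equation}\label{eqCartier}
\ch^Y_{Y_s}\big(\mathcal E(-D)\to\mathcal E\big)\cap[Y]
=\ch(\mathcal E)\,\frac{1-\exp(-c_1(\sO(D)))}{c_1(\sO(D))}\cap[D].
\end{equation}

\begin{defin}
For $Q\in\cT$, put
\[
\ch(Q)=\frac1{\deg h}\,h_*\big(\ch^Y_{Y_s}(\mathcal E_1\to\mathcal E_0)\cap[Y]\big)
\in A_*(\fX_s).
\]
We write $\ch_l(Q)$ for its component in $A_{d+1-l}(\fX_s)$.
\end{defin}

\begin{lemm}
The class $\ch(Q)$ is well defined, and additive in exact sequences of $\cT$.
\end{lemm}

\begin{proof}
Two choices of $Q_Y$ become isomorphic on a larger model, and enlarging the model
does not change the class, by the projection formula. A surjection $Q\to Q''$ comes
from a surjection $Q_Y\to Q''_Y$ of good sheaves. Its kernel is good. The formation
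of this kernel commutes with pull-back to $\mathcal Z$, because the resolution of
$Q''_Y$ stays exact. Additivity therefore follows from that of $\ch^Y_{Y_s}$.
\end{proof}

\subsection{The Frobenius twist}

Since $\Omega$ is algebraically closed, $x\mapsto x^p$ is an isomorphism of sheaves
of rings $\sO/p^{1/p}\to\sO/p$. If $Q\in\cT$ is killed by $p^{1/p}$, we write
$Q^{(p)}\in\cT$ for its base change along this isomorphism. The functor
$Q\mapsto Q^{(p)}$ is exact.

\begin{prop}\label{proFrob}
If $Q\in\cT$ is killed by $p^{1/p}$, then $\ch_l(Q^{(p)})=p^l\ch_l(Q)$.
\end{prop}

\begin{proof}
Choose a resolution $\mathcal E_1\to\mathcal E_0$ as above, and a complete flag in
the common generic fibre of these two bundles. On a larger model it extends to
flags of subbundles in both. By the snake lemma, $Q$ has a filtration whose graded
pieces are of the form $\mathcal L/\mathcal L(-D)$, with $\mathcal L$ a line bundle
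and $D$ an effective Cartier divisor in the special fibre. These pieces are killed
by $p^{1/p}$. By exactness and additivity we may assume that
$Q=\mathcal L/\mathcal L(-D)$.

The twist raises the transition functions of $\mathcal L$ and the local equations
of $D$ to the $p$-th power. Hence
\[
Q^{(p)}\simeq\mathcal L^{\otimes p}/\mathcal L^{\otimes p}(-pD).
\]
By \eqref{eqCartier}, $\ch_l(Q)$ is obtained by applying to $[D]$ a homogeneous
polynomial of degree $l-1$ in $c_1(\mathcal L)$ and $c_1(\sO(D))$. Each of these
three classes is multiplied by $p$.
\end{proof}

\subsection{Lattices}

Let $\Spec R$ be an affine open subset of a model, and let $R^+$ be the integral
closure of $R$ in $\Omega$. We call the $p$-adic completion $S$ of $R^+$ a
\emph{chart}. The maps between charts are those induced by inclusions in $\Omega$.
A chart is an $\cO_C$-algebra without $p$-torsion, and Frobenius induces a
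bijection $S/p^{1/p}\to S/p$. It is therefore a perfectoid ring \cite[Lemma
3.10]{BMS}.

Let $\mathcal Z_s\subset\mathcal Z$ be the locus where $p$ is not invertible. For a
model $Y$, take the $p$-adic completion of the structure sheaf of its normalisation
in $\Omega$, and pull it back to $\mathcal Z_s$. Let $\hO$ be the colimit of these
sheaves. Its stalks are filtered colimits of charts. It has no $p$-torsion, it
satisfies $\hO/p^n=\sO/p^n$, and its stalks are local rings with $p$ in the maximal
ideal. A family of finite projective modules over the charts above some model,
compatible with base change, defines a locally free $\hO$-module.

A \emph{lattice} in an $\hO[1/p]$-module $V$ is a finite locally free
$\hO$-submodule $L$ such that $L[1/p]=V$. Any two lattices $L_1,L_2$ contain a
third one $L_3$, by quasi-compactness. We put
\[
[L_1:L_2]=\ch(L_1/L_3)-\ch(L_2/L_3),
\]
and write $[L_1:L_2]_l$ for the component of degree $l$. This does not depend on
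$L_3$, and $[L_1:L_2]+[L_2:L_3]=[L_1:L_3]$ for any three lattices.

\begin{lemm}\label{lemLat}
\begin{enumerate}
\item Let $0\to V'\to V\to V''\to0$ be an exact sequence of $\hO[1/p]$-modules
which admit lattices. If $L$ is a lattice in $V$, then $L'=L\cap V'$ and the image
$L''$ of $L$ in $V''$ are lattices. Moreover
\[
[L_1:L_2]=[L_1':L_2']+[L_1'':L_2''].
\]
\item Let $\mathcal E$ be a vector bundle on $X$. Its pull-back to $\hO[1/p]$
admits lattices. For any such lattice $L$ and any $a\in C^\times$,
\[
[L:aL]_l=v(a)\,\spe\big(\ch_{l-1}(\mathcal E)\cap[X]\big).
\]
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Choose a lattice $N$ of $V''$ with $p^nN\subset L''\subset N$. Then
$L''/p^nN$ is a finitely generated submodule of $N/p^nN$. By the Smith normal form,
$N$ has local bases $(e_i)$ such that $L''=\bigoplus a_i\hO e_i$, with $a_i$
dividing $p^n$. So $L''$ is a lattice. Then $L'$ is locally a direct summand of
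$L$, and is also a lattice. The formula reduces to the case $L_2\subset L_1$, where
it follows from the snake lemma.

(2) The bundle $\mathcal E$ extends to a vector bundle on some blow-up of $\fX$
with centre in the special fibre, which gives a lattice. Since
$[aL_1:aL_2]=[L_1:L_2]$, the class $[L:aL]$ does not depend on $L$. We may assume
that $a$ is algebraic and integral. Now apply \eqref{eqCartier} to the principal
divisor of $a$ on a normal model, whose cycle is $v(a)$ times that of $p$.
\end{proof}

\section{The Hodge--Tate map}\label{sect3}

\subsection{The period class}

Let $G$ be a $p$-divisible $\cO$-module over $\fX$, with Cartier dual $G^D$. Its
contravariant Dieudonn\'e crystal gives an exact sequence of vector bundles on the
$p$-adic completion of $\fX$. By Grothendieck's existence theorem we regard it as a
sequence on $\fX$,
\begin{equation}\label{eqHodge}
0\longrightarrow\omega_G\longrightarrow H\longrightarrow\Lie(G^D)\longrightarrow0 .
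\end{equation}
The module $H$ is locally projective over $\cO\otimes_{\ZZ_p}\sO_\fX$ (Lemma
\ref{lemProj} below). So its base change $H_\tau$ along
$\tau\otimes1:\cO\otimes\sO_\fX\to\sO_\fX$ is a vector bundle. Over $X$, the
$\tau$-part of \eqref{eqHodge} is an exact sequence
\[
0\longrightarrow\omega_{G,\tau}\longrightarrow H_\tau|_X\longrightarrow
\Lie(G^D)_\tau\longrightarrow0 .
\]
By Lemma \ref{lemLat}, the lattice $H_\tau\otimes\hO$ induces lattices
$\omega_\tau$ in $\omega_{G,\tau}\otimes\hO[1/p]$ and $\ell_\tau$ in
$\Lie(G^D)_\tau\otimes\hO[1/p]$.

Fix a basis $\varepsilon=(\zeta_{p^n})_n$ of $\ZZ_p(1)$, and put
$T=\Hom(T_pG(\Omega),\ZZ_p)$. This is a free $\cO$-module, which $\varepsilon$
identifies with $T_pG^D(\Omega)$. The $\Omega$-points of a finite $R$-scheme are
defined over $R^+$. Hence, over any chart $S$, an element $y\in T$ gives a morphism
$y:G\to\mu_{p^\infty}$, and an element $t\in T_pG(\Omega)$ gives a morphism
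$t^D:G^D\to\mu_{p^\infty}$. We obtain the Hodge--Tate maps
\[
\Lie(G^D)\otimes S\overset{\beta}{\longrightarrow}T\otimes_{\ZZ_p}S
\overset{\alpha}{\longrightarrow}\omega_G\otimes S,
\qquad
\alpha(y)=y^*\frac{dz}z,\quad\beta(w)(t)=\Lie(t^D)(w).
\]
In the notation of \cite{Her}, $\alpha$ is $\alpha_{G^D}$ and $\beta$ is the
transpose of $\alpha_G$. After inverting $p$ these maps form a short exact
sequence; this also follows from Proposition \ref{proM}. Put
$T_\tau=T\otimes_{\cO,\tau}\hO$. The $\tau$-part of the sequence is
\begin{equation}\label{eqHT}
0\to\Lie(G^D)_\tau\otimes\hO[1/p]\overset{\beta_\tau}{\longrightarrow}T_\tau[1/p]
\overset{\alpha_\tau}{\longrightarrow}\omega_{G,\tau}\otimes\hO[1/p]\to0 .
\end{equation}
The lattice $T_\tau$ induces lattices $\ell^\natural_\tau=\beta_\tau^{-1}(T_\tau)$
and $\omega_\tau^\natural=\alpha_\tau(T_\tau)$.

\begin{defin}\label{defper}
The \emph{period class} of $G$ at $\tau$, in degree $l$, is
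\[
\Per_l(G,\tau)=[\omega_\tau^\natural:\omega_\tau]_l+[\ell_\tau^\natural:\ell_\tau]_l
\in A_{d+1-l}(\fX_s).
\]
\end{defin}

\begin{exemple}\label{exPoint}
Suppose that $\fX=\Spec\cO_K$ and that $F$ is unramified. Identify $A_0(\fX_s)$
with $\QQ$ so that $\spe[X]=1$. Then
\[
\Per_1(G,\tau)=\deg\Coker(\alpha_{G,\tau}\otimes1)
-\deg\Coker(\alpha_{G^D,\tau}\otimes1).
\]
\end{exemple}

\subsection{Recollections on Dieudonn\'e modules}

For a chart $S$, put $A=W(S^\flat)$. It has a bijective Frobenius $\phi$ and a
surjection $\theta:A\to S$. Let
\[
u=[\varepsilon^{1/p}]-1,\qquad\xi=\phi(u)/u .
\]
These elements are not zero divisors, $\xi$ generates $\Ker\theta$, and
$\theta(\phi^{-n}u)=\zeta_{p^{n+1}}-1$ has valuation $1/(p^n(p-1))$ for $n\geq0$;
see \cite[\S3]{BMS}. We put
\[
B=\cO\otimes_{\ZZ_p}A,\qquad\phi=1\otimes\phi,\qquad
\theta_\tau=\tau\otimes\theta:B\longrightarrow S .
\]
For a $B$-module $P$ we write $\theta_\tau P$ and $\phi^nP$ for its base changes
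along $\theta_\tau$ and $\phi^n$. If $P\subset T\otimes A$, then $\phi^nP$ is
identified with the image of $P$ under $1\otimes\phi^n$.

We use Dieudonn\'e theory over perfectoid rings, with the contravariant
normalisation of \cite{ALB}.

\begin{theor}[\cite{Lau}, {\cite[Theorems 14.4.1 and 17.5.2]{SW}},
{\cite[\S4]{ALB}}]\label{thmDieu}
To a $p$-divisible group $G$ over $S$ one can attach a finite projective $A$-module
$M(G)$, of rank equal to the height of $G$, with an injective $\phi$-linear
endomorphism $\phi$. This is contravariant in $G$ and compatible with base change
in $S$, and it has the following properties.
\begin{enumerate}
\item For $M=M(G)$ we have $\xi M\subset\phi M\subset M$, and the Hodge sequence
\eqref{eqHodge} over $S$ is naturally identified with
\[
0\longrightarrow\xi M/\xi\phi M\longrightarrow\phi M/\xi\phi M\longrightarrow
\phi M/\xi M\longrightarrow0 .
\]
\item We have $M(\QQ_p/\ZZ_p)=A$ and $M(\mu_{p^\infty})=uA$, and the morphism
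$\varepsilon:\QQ_p/\ZZ_p\to\mu_{p^\infty}$ induces the inclusion $uA\subset A$.
\end{enumerate}
\end{theor}

We identify $M/\phi M$ with $\omega_G\otimes S$ through multiplication by $\xi$.

\begin{lemm}\label{lemProj}
Let $G$ be a $p$-divisible $\cO$-module over $\fX$. Then $M(G)$ is finite
projective over $B$, and $H$ is locally projective over $\cO\otimes\sO_\fX$.
\end{lemm}

\begin{proof}
The ring $B$ is the product of the rings $B_\iota=\cO\otimes_{W(k_F),\iota}A$,
where $\iota$ runs over the embeddings of the residue field $k_F$ of $F$ in
$\overline\FF_p$. Write $M=\prod M_\iota$ accordingly. A maximal ideal $\mathfrak m$
of $A$ is the kernel of a map $A\to W(k)\to k$, with $k$ a perfect field. The module
$M_\iota\otimes_AW(k)$ has no torsion over the discrete valuation ring
$\cO\otimes_{W(k_F),\iota}W(k)$, so it is free. Hence $M_\iota\otimes k$ is free
over $B_\iota\otimes k$. Lifting a basis gives a surjection
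$B_{\iota,\mathfrak m}^{\,n}\to M_{\iota,\mathfrak m}$ between free
$A_{\mathfrak m}$-modules of the same rank, which is an isomorphism. As $M$ is
finitely presented over $B$, it is projective.

The same argument applies to $H$ at a closed point of $\fX$. Such a point lies in
$\fX_s$, and the fibre of $H$ there is the reduction of a classical Dieudonn\'e
module.
\end{proof}

\begin{prop}\label{proM}
There is a natural $B$-linear and $\phi$-equivariant embedding of $M=M(G)$ in
$T\otimes A$, such that
\[
u(T\otimes A)\subset M\subset T\otimes A .
\]
Up to units of $\cO_C$, the map $\beta:\phi M/\xi M\to T\otimes S$ is induced by
this embedding, and $\alpha(y)$ is the class of $uy$ in $M/\phi M$.
\end{prop}

\begin{proof}
Define $j:M\to T\otimes A$ by $j(m)(t)=t^*m$, for $t:\QQ_p/\ZZ_p\to G$. Define
$i:T\otimes uA\to M$ by $i(y\otimes a)=y^*a$, for $y:G\to\mu_{p^\infty}$. Since
$y\circ t=\langle y,t\rangle\varepsilon$, the composite $j\circ i$ is the
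inclusion. The three modules are projective of the same rank over $A$, so locally
$\det j$ divides a power of $u$. Hence $j$ is injective.

The descriptions of $\beta$ and $\alpha$ follow from the naturality of Theorem
\ref{thmDieu}(1) for the morphisms $t$ and $y$. The units come from the choice of
bases of $\Lie(\mu_{p^\infty})$ and $\omega_{\mu_{p^\infty}}$ over $\cO_C$.
\end{proof}

\subsection{Strategy}

As $\theta(u)=\zeta_p-1$ is not zero, $\theta_\tau M$ is a lattice in
$T_\tau[1/p]$. We first compare it with the \'etale lattice $T_\tau$, which gives
the Euler factor. We then compare it with the de Rham lattice
$H_\tau\otimes\hO=\theta_\tau\phi M$, which gives the two other terms.

\section{Frobenius lattices and factorisation of periods}\label{sect4}

In this section $T$ is any finite free $\cO$-module.

\begin{defin}\label{defFL}
A \emph{Frobenius lattice} in $T$ is a family of finite projective $B$-submodules
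$M\subset T\otimes_{\ZZ_p}A$, indexed by the charts and compatible with base
change, with the following properties.
\begin{enumerate}
\item We have $\phi M\subset M$, and $u^w(T\otimes A)\subset M$ for some fixed
$w\geq1$.
\item The $B$-module $M/\phi M$ has a finite filtration with graded pieces
$\mathcal E_j\otimes S$, where the $\mathcal E_j$ are vector bundles on $\fX$ with
an action of $\cO$, and $A$ acts through $\theta$. These data are compatible with
base change.
\end{enumerate}
We write $\mathcal E_\tau$ for the $\tau$-eigenbundle of $\bigoplus_j\mathcal E_j$
over $X$.
\end{defin}

By Lemma \ref{lemProj} and Proposition \ref{proM}, a $p$-divisible $\cO$-module
gives a Frobenius lattice with $w=1$ and $\mathcal E_\tau=\omega_{G,\tau}$.

\subsection{The elementary factors}

\begin{lemm}\label{lemXi}
The kernel of $\theta_\tau:B\to S$ is generated by an element
$\xi_\tau\in\cO\otimes W(\cO_C^\flat)$ which is not a zero divisor in $B$. For
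$n\geq0$,
\[
v\big(\theta_\tau(\phi^{-n}\xi_{\tau'})\big)=
\begin{cases}
0&\text{if }\bar\tau'\neq\sigma^n\bar\tau,\\
1/(ep^n)&\text{if }\bar\tau'=\sigma^n\bar\tau\text{ and }n\geq1,\\
v(\tau\pi-\tau'\pi)&\text{if }\bar\tau'=\bar\tau\text{ and }n=0.
\end{cases}
\]
\end{lemm}

\begin{proof}
Write $B=\prod B_\iota$ as in Lemma \ref{lemProj}. Each $B_\iota$ is $\pi$-adically
complete without $\pi$-torsion, and $B_\iota/\pi=S^\flat$. The map $\phi$ sends
$B_\iota$ to $B_{\sigma\iota}$, and $\theta_\tau$ factors through $B_{\bar\tau}$.
Choose a system $(\tau\pi)^\flat$ of $p$-power roots of $\tau\pi$. Let $\xi_\tau$
be equal to $\pi-[(\tau\pi)^\flat]$ in $B_{\bar\tau}$, and to $1$ in the other
factors. It is not a zero divisor, since this holds modulo $\pi$.

The map $B_{\bar\tau}/\xi_\tau\to S$ reduces modulo $\pi$ to the isomorphism
$S^\flat/(\tau\pi)^\flat\simeq S/\tau\pi$. As $S$ has no torsion, the kernel $J$ of
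$B_{\bar\tau}\to S$ satisfies $J=(\xi_\tau)+\pi J$. By completeness,
$J=(\xi_\tau)$.

Finally, $\theta_\tau(\phi^{-n}\xi_{\tau'})$ equals $\tau\pi-(\tau'\pi)^{1/p^n}$ if
$\bar\tau'=\sigma^n\bar\tau$, and equals $1$ otherwise.
\end{proof}

Let $M$ be a Frobenius lattice. Order the embeddings in any way. On a suitable
model, the resulting filtration of $\mathcal E_j|_X$ by sums of eigenbundles
extends to a filtration by subbundles. Over the charts above this model we get a
chain
\begin{equation}\label{eqChain}
\phi M=M_0\subset M_1\subset\dots\subset M_s=M,
\qquad M_i/M_{i-1}=\mathcal F_i\otimes S .
\end{equation}
Here $\mathcal F_i$ is a vector bundle on the model, and $B$ acts on
$\mathcal F_i\otimes S$ through $\theta_{\tau_i}$ for some $\tau_i\in\cI$. The
generic fibres of the $\mathcal F_i$ are the pull-backs of the eigenbundles of the
$\mathcal E_j$. By Lemma \ref{lemXi}, $M_i/M_{i-1}$ is finitely presented of
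projective dimension at most $1$ over $B$. By descending induction, every $M_i$ is
finite projective over $B$.

\subsection{Reduction to characteristic $p$}

Let $0<r\leq1/e$ be rational. The reduction $B\to S/p^r$ of $\theta_\tau$ kills
$\pi$, so it depends only on $\iota=\bar\tau$. Denote it by $\rho_{\iota,r}$, and
write $P_{\iota,r}$ for the base change of a $B$-module $P$ along it. If
$\theta_\tau P$ is killed by $p^r$, then $\theta_\tau P=P_{\bar\tau,r}$.

\begin{lemm}\label{lemTwist}
Let $P$ be a family of finitely presented $B$-modules over the charts above some
model, compatible with base change. If $p^nr\leq1/e$, then
\[
\ch_l\big((\phi^nP)_{\sigma^n\iota,\,p^nr}\big)=p^{nl}\ch_l(P_{\iota,r}).
\]
\end{lemm}

\begin{proof}
We may assume that $n=1$. For $b\in B$ we have
\[
\rho_{\sigma\iota,pr}(\phi b)=\rho_{\iota,r}(b)^p\quad\text{in }S/p^{pr}.
\]
Indeed, both sides are ring homomorphisms in $b$. They agree on $\cO$ by the
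definition of $\sigma$, and on $A$ because $\theta(\phi a)\equiv\theta(a)^p$ modulo
$p$. Hence $(\phi P)_{\sigma\iota,pr}=(P_{\iota,r})^{(p)}$ in $\cT$. Since
$r\leq1/p$, Proposition \ref{proFrob} applies.
\end{proof}

\subsection{The Euler factor}

\begin{theor}\label{thmEuler}
Let $M$ be a Frobenius lattice, let $l\geq1$, and put
$x_\tau=\spe(\ch_{l-1}(\mathcal E_\tau)\cap[X])$. Then
\[
[T_\tau:\theta_\tau M]_l=Z_\tau(x,l).
\]
\end{theor}

\begin{proof}
Let $N$ be a finite projective $B$-module with $M\subset N\subset T\otimes A$. The
inclusion $N\to T\otimes A$ has an inverse up to multiplication by $u^w$. So
$\theta_\tau N$ embeds in $T_\tau$ as a lattice. This applies to the modules
$\phi^{-n}M_i$ for $n\geq1$, since they contain $\phi^{-n+1}M\supset M$. Put
\[
c_n=[T_\tau:\theta_\tau\phi^{-n}M]_l\quad(n\geq0),\qquad
a_n=\frac{p^{-nl}}e\sum_{\bar\tau'=\sigma^n\bar\tau}x_{\tau'}\quad(n\geq1).
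\]

\emph{Step 1: we have $c_{n-1}-c_n=a_n$ for $n\geq1$.} Applying $\phi^{-n}$ and
then $\theta_\tau$ to \eqref{eqChain}, we get
\[
c_{n-1}-c_n=\sum_{i=1}^s\ch_l(\theta_\tau\phi^{-n}P_i),
\qquad P_i=M_i/M_{i-1}.
\]
The module $\theta_\tau\phi^{-n}P_i$ is killed by
$\theta_\tau(\phi^{-n}\xi_{\tau_i})$. By Lemma \ref{lemXi} it is zero unless
$\bar\tau_i=\sigma^n\bar\tau$. In that case it is killed by $p^r$ with
$r=1/(ep^n)$, so it equals $(\phi^{-n}P_i)_{\bar\tau,r}$. Lemma \ref{lemTwist}
gives
\[
\ch_l(\theta_\tau\phi^{-n}P_i)=p^{-nl}\ch_l\big((P_i)_{\bar\tau_i,1/e}\big)
=p^{-nl}\ch_l\big(\mathcal F_i/p^{1/e}\mathcal F_i\big).
\]
By Lemma \ref{lemLat}(2), the sum of these classes is $a_n$.

\emph{Step 2: we have $c_{n+f}=p^{-fl}c_n$ for large $n$.} Let
$P=(T\otimes A)/M$, so that $c_n=\ch_l(\theta_\tau\phi^{-n}P)$. As $P$ is killed by
$u^w$, the module $\theta_\tau\phi^{-n}P$ is killed by $p^{r_n}$, where
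$r_n=w/(p^n(p-1))$. If $r_n\leq1/e$, it therefore equals
$(\phi^{-n}P)_{\bar\tau,r_n}$. Since $r_n=p^fr_{n+f}$ and
$\sigma^f\bar\tau=\bar\tau$, Lemma \ref{lemTwist} gives $c_n=p^{fl}c_{n+f}$.

\emph{Step 3.} By Step 1, the class $c_n-\sum_{m>n}a_m$ does not depend on $n$. By
Step 2 and the relation $a_{m+f}=p^{-fl}a_m$, it is multiplied by $p^{-fl}$ when a
large $n$ is replaced by $n+f$. As $p^{-fl}\neq1$, it is zero. For $n=0$ this is
the theorem.
\end{proof}

\begin{rema}
No inequality between $w$ and $p$ is needed. We pass to characteristic $p$ only for
the elementary factors and for a distant tail of the chain, and these are killed by
$p^{1/e}$ whatever the weight.
\end{rema}

\section{The period formula}\label{sect5}

\subsection{The main theorem}

Let $G$ be a $p$-divisible $\cO$-module over $\fX$, let $M=M(G)$, and fix
$\tau\in\cI$. We choose the chain \eqref{eqChain} with $\tau$ as the first
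embedding. Then $\mathcal F_1=\omega_G[\tau]$ is the subbundle of $\omega_G$ on
which $\cO$ acts through $\tau$, on a suitable model, and $\tau_i\neq\tau$ for
$i\geq2$. Put
\[
\mathfrak d=\prod_{\tau'\neq\tau,\ \bar\tau'=\bar\tau}(\tau\pi-\tau'\pi).
\]

\begin{lemm}\label{lemDiff}
The map $\omega_G\to H\to H_\tau$ sends $\omega_G[\tau]\otimes\hO$ isomorphically
onto $\mathfrak d\,\omega_\tau$.
\end{lemm}

\begin{proof}
On a suitable model $Y$, the lattice $\omega_\tau$ comes from the subbundle of
$H_\tau$ which extends $\omega_{G,\tau}$. The factor of $\cO\otimes\sO_Y$ indexed
by $\bar\tau$ is $\sO_Y[z]/\prod_{\bar\tau'=\bar\tau}(z-\tau'\pi)$. In this ring
the annihilator of $z-\tau\pi$ is generated by the product of the other linear
factors, whose value at $\tau\pi$ is $\mathfrak d$. As $H$ is locally projective
over $\cO\otimes\sO_Y$, the submodule $H[\tau]$ on which $\cO$ acts through $\tau$
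maps isomorphically onto $\mathfrak dH_\tau$. Since $H/\omega_G$ has no torsion,
$\omega_G[\tau]$ consists of the sections of $H[\tau]$ which lie in $\omega_G$ at
the generic point. Its image is therefore $\mathfrak d\,\omega_\tau$.
\end{proof}

\begin{prop}\label{proM1}
The module $\theta_\tau M_1$ is a lattice in $T_\tau[1/p]$, and
\[
[\theta_\tau M:\theta_\tau M_1]_l
=\sum_{\tau'\neq\tau,\ \bar\tau'=\bar\tau}v(\tau\pi-\tau'\pi)\,x_{\tau'} .
\]
The lattices which it induces on the two ends of \eqref{eqHT} are $\ell_\tau$ and
$(\zeta_p-1)\mathfrak d\,\omega_\tau$.
\end{prop}

\begin{proof}
For $i\geq2$, the quotient $M_i/M_{i-1}$ is killed by $\xi_{\tau_i}$, and
$\theta_\tau(\xi_{\tau_i})\neq0$. So $\theta_\tau M_{i-1}\to\theta_\tau M_i$ is an
inclusion of lattices. Its cokernel is
$\mathcal F_i\otimes S/\theta_{\tau_i}(\xi_\tau)$. The first two assertions now
follow from Lemmas \ref{lemXi} and \ref{lemLat}(2).

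Applying $\theta_\tau$ to $\phi M\subset M_1$ gives an exact sequence
\[
H_\tau\otimes\hO\longrightarrow\theta_\tau M_1\overset{\mathrm{pr}}{\longrightarrow}
\omega_G[\tau]\otimes\hO\longrightarrow0 .
\]
By Proposition \ref{proM}, the image of the first map in $T_\tau$ is
$\beta_\tau(\ell_\tau)$. By the same proposition, for $m\in M$ the image of $m$
under $\alpha$ is, up to a unit, the class of $um$ in $M/\phi M$. Hence the
restriction of $\alpha_\tau$ to $\theta_\tau M_1$ is, up to a unit,
$(\zeta_p-1)\mathrm{pr}$ followed by the injection of Lemma \ref{lemDiff}. Its
kernel is $\beta_\tau(\ell_\tau)$ and its image is
$(\zeta_p-1)\mathfrak d\,\omega_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We compute $[T_\tau:\theta_\tau M_1]_l$ in two ways. By Proposition \ref{proM1} and
Lemma \ref{lemLat},
\begin{align*}
[T_\tau:\theta_\tau M_1]_l
&=[\ell_\tau^\natural:\ell_\tau]_l
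+[\omega_\tau^\natural:(\zeta_p-1)\mathfrak d\,\omega_\tau]_l\\
&=\Per_l(G,\tau)+\Big(\frac1{p-1}+v(\mathfrak d)\Big)x_\tau .
\end{align*}
By Theorem \ref{thmEuler} and Proposition \ref{proM1},
\[
[T_\tau:\theta_\tau M_1]_l=Z_\tau(x,l)
+\sum_{\tau'\neq\tau,\ \bar\tau'=\bar\tau}v(\tau\pi-\tau'\pi)\,x_{\tau'} .
\]
The last sum equals $v(\mathfrak d)x_\tau-\Art_\tau(x)$, and the theorem follows.
\end{proof}

\subsection{Compatibilities}

The theorem has a consequence in which the Hodge--Tate map no longer appears.

\begin{corr}\label{corIsog}
Let $G\to G'$ be an $\cO$-linear isogeny over $\fX$, and regard $H_\tau(G')$ as a
submodule of $H_\tau(G)$. Then
\[
\ch_l\big(H_\tau(G)/H_\tau(G')\big)=0\qquad\text{for all }l\geq2 .
\]
\end{corr}

\begin{proof}
The isogeny identifies the Hodge sequences and the Hodge--Tate sequences of $G$ and
$G'$ after inverting $p$. By Lemma \ref{lemLat}(1),
\[
[H_\tau(G):H_\tau(G')]_l=[T_\tau(G):T_\tau(G')]_l-\Per_l(G,\tau)+\Per_l(G',\tau).
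\]
The two period classes are equal by Theorem \ref{thmA}. The module
$T_\tau(G)/T_\tau(G')$ is a direct sum of modules $\sO/(\tau\pi)^k$. Their Chern
characters vanish in degrees $l\geq2$, by Lemma \ref{lemLat}(2).
\end{proof}

We now compare Theorem \ref{thmA} with three known computations. They are not used
elsewhere.

\begin{exemple}[Lubin--Tate groups]
Let $F$ be unramified and let $G$ be the Lubin--Tate group attached to $\tau_0$,
over a point. For $l=1$ we have $x_{\tau_0}=1$, and the other $x_\tau$ vanish. For
$\tau=\sigma^i\tau_0$ with $0<i<f$, the theorem gives
\[
\Per_1(G,\tau)=\sum_{n\geq1,\ n\equiv-i\ (f)}p^{-n}=\frac{p^i}{p^f-1}.
\]
This is the valuation of the corresponding Lubin--Tate period \cite[\S5.1]{Her}.
\end{exemple}

\begin{exemple}[Near the $\mu$-ordinary locus]
In the setting of Example \ref{exPoint}, let $(p_\tau,q_\tau)$ be the signature of
$G$, so that $x_\tau=p_\tau$. Suppose that \eqref{eqHer} applies to $G$ and to
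$G^D$. The constant in that formula is
\[
K_\tau=\sum_{j=1}^{f-1}\frac{p^j\max(0,q_\tau-q_{\sigma^{-j}\tau})}{p^f-1}.
\]
Since $\Ha_\tau(G)=\Ha_\tau(G^D)$, subtracting the two formulas gives
\[
\Per_1(G,\tau)=\sum_{j=1}^{f-1}\frac{p^j(p_{\sigma^{-j}\tau}-p_\tau)}{p^f-1}
=\sum_{n\geq1}p^{-n}(p_{\sigma^n\tau}-p_\tau),
\]
in agreement with the theorem.
\end{exemple}

\begin{exemple}[Curves]
Take $\cO=\ZZ_p$, $d=1$ and $l=2$, and divide degrees on $\fX_s$ by the
ramification index of $K$. For any $G$ the theorem gives
\[
\deg\Per_2(G)=\Big(\frac1{p^2-1}-\frac1{p-1}\Big)\deg\omega_G
=-\frac p{p^2-1}\deg\omega_G .
\]
Suppose that $\fX$ is smooth and that $G$ is a versal family of height $2$ and
dimension $1$, as on a Shimura curve over $\QQ$ with good reduction. Then
$\omega^\natural=\omega(-D)$ and $\ell^\natural=\ell(D)$, where the vertical
divisor $D$ is given by the function $\min(\Ha,\frac p{p+1})/(p-1)$. It lies above
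the $(p-1)\deg\omega_G$ supersingular points, so $\deg\Per_2(G)=D^2$. Each of these
points contributes a segment of length $p/(p+1)$ on which the function has slope
$1/(p-1)$. Thus
\[
D^2=-(p-1)\deg\omega_G\cdot\frac p{p+1}\cdot\frac1{(p-1)^2},
\]
which is the same number. In this case the Euler factor at $s=2$ corresponds to the
bound $p/(p+1)$ of Lubin and Katz \cite{Katz} for the canonical subgroup.
\end{exemple}

\section{Application to global families}\label{sect6}

Let $E/\QQ$ be a finite Galois extension with group $\Gamma$, and let $k$ be a
number field containing $E$. Let $\mathcal X$ be a flat projective $\cO_k$-scheme
whose generic fibre is geometrically integral of dimension $d$. Let $\mathcal A$ be
an abelian scheme over $\mathcal X$ with an action of $\cO_E$. Fix an integer $l$
with $1\leq l\leq d+1$, and line bundles $\mathcal L_1,\dots,\mathcal L_{d+1-l}$ on
$\mathcal X$. Let $\lambda$ be the product of their first Chern classes. We regard
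$\gamma\in\Gamma$ as an embedding $E\to k$, and put
\[
x_\gamma=\deg\big(\lambda\cdot\ch_{l-1}(\omega_{\mathcal A,\gamma})
\cap[\mathcal X_k]\big)\in\QQ .
\]

Let $j:k\to\overline\QQ_p$ be an embedding. Let $K$ be the closure of its image,
$e_K$ the ramification index of $K$, and $\fX=\mathcal X\otimes\cO_K$. The
embedding $j\gamma$ determines a prime $\mathfrak p$ of $E$, and extends to an
embedding of $F=E_{\mathfrak p}$. Define
\begin{align*}
\per_j(\gamma)&=\frac1{e_K}\deg\big(\lambda\cap
\Per_l(\mathcal A[\mathfrak p^\infty],j\gamma)\big)+\frac{x_\gamma}{p-1},\\
\per_p(\gamma)&=\frac1{[k:\QQ]}\sum_{j:k\to\overline\QQ_p}\per_j(\gamma),
\end{align*}
where the degree is taken over the residue field of $K$. By Lemma \ref{lemLat}(2),
adding $x_\gamma/(p-1)$ amounts to replacing $\omega^\natural$ by
$(\zeta_p-1)^{-1}\omega^\natural$. This removes the period of the Tate twist.

For a character $\chi$ of $\Gamma$, let $L_p(\chi,s)$ be the Euler factor at $p$ of
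its Artin $L$-function. Let $\mathfrak f(\chi)=\prod_pp^{f_p(\chi)}$ be its Artin
conductor.

\begin{prop}\label{proLocal}
For every prime $p$ and every irreducible character $\chi$ of $\Gamma$,
\[
\log p\sum_\gamma\chi(\gamma)\per_p(\gamma)
=-\frac1{\chi(1)}\left(\frac{L_p'(\bar\chi,l)}{L_p(\bar\chi,l)}
+f_p(\chi)\log p\right)\sum_\gamma\chi(\gamma)x_\gamma .
\]
\end{prop}

\begin{proof}
The embedding $j$ determines an inertia group $I\subset\Gamma$ of order $e$, and a
Frobenius coset $\Phi I$. The embeddings of $F$ are the $jg\gamma$, with $g$ in the
decomposition group. Let $\tau=j\gamma$. The embedding $\tau'=jg\gamma$ satisfies
$\bar\tau'=\sigma^n\bar\tau$ exactly when $g\in\Phi^nI$. For $g\in I$ with
$g\neq1$, we have $v(\tau\pi-\tau'\pi)=i(g)/e$, where $i$ is the usual ramification
function \cite[Chapter IV]{Ser}. Specialisation multiplies degrees by $e_K$. So
Theorem \ref{thmA} reads
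\[
\per_j(\gamma)=\sum_{g\in\Gamma}m_j(g)\,x_{g\gamma},
\]
where $m_j=\sum_gm_j(g)[g]\in\QQ[\Gamma]$ is given by
\[
m_j=\frac1e\sum_{n\geq1}p^{-nl}\sum_{g\in\Phi^nI}[g]
-\frac1e\sum_{g\in I,\ g\neq1}i(g)\,([1]-[g]).
\]
By the definitions of the Euler factor and of the conductor \cite[Chapter
VI]{Ser},
\[
\bar\chi(m_j)\log p=-\frac{L_p'(\bar\chi,l)}{L_p(\bar\chi,l)}-f_p(\chi)\log p .
\]

The element $m_j$ depends only on the restriction of $j$ to $E$, and changing this
restriction by an element of $\Gamma$ conjugates it. Hence the average $m$ of the
$m_j$ is central, and $\bar\chi(m)=\bar\chi(m_j)$. By Schur's lemma,
\[
\sum_gm(g)\chi(g^{-1}h)=\frac{\bar\chi(m)}{\chi(1)}\,\chi(h)
\qquad\text{for all }h\in\Gamma .
\]
Multiplying by $x_h$ and summing over $h$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $l\geq2$ the Euler product converges absolutely. Summing Proposition
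\ref{proLocal} over $p$, we obtain
\[
-\frac1{\chi(1)}\left(\frac{L'(\bar\chi,l)}{L(\bar\chi,l)}
+\log\mathfrak f(\chi)\right)\sum_\gamma\chi(\gamma)x_\gamma .
\]
Let $a\in\{0,1\}$ have the parity of $l$. In the rest of the proof $\pi$ is the
real number, and $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. By the hypothesis on
$\chi$, the completed $L$-function is
\[
\Lambda(\chi,s)=\mathfrak f(\chi)^{s/2}\,\Gamma_{\mathbb R}(s+a)^{\chi(1)}L(\chi,s).
\]
Its gamma factor is finite and non-zero at $s=l$ and at $s=1-l$. The functional
equation says that $\Lambda(\chi,1-s)$ is a constant multiple of
$\Lambda(\bar\chi,s)$. So $L(\chi,1-l)\neq0$, and
\[
-\frac{L'(\bar\chi,l)}{L(\bar\chi,l)}-\log\mathfrak f(\chi)
=\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\chi(1)\,\kappa,
\]
where
\[
\kappa=-\log\pi+\frac12\psi\Big(\frac{l+a}2\Big)+\frac12\psi\Big(\frac{1-l+a}2\Big).
\]
As $(1-l+a)/2$ is half an odd integer, the reflection formula gives
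$\psi(\frac{1-l+a}2)=\psi(\frac{l+1-a}2)$. The duplication formula then gives
$\kappa=\psi(l)-\log2\pi$.
\end{proof}

\begin{rema}
For $l=1$, Proposition \ref{proLocal} still holds at every prime. The sum over $p$
is then the one which Colmez has to regularise.
\end{rema}

\end{document}
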